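# Concentration of Wigner functions on sets of given volume

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We ask whether Gaussians and balls maximize the $L^p$ norm of a Wigner function over sets of given volume. For $p=2$ this is the Faber–Krahn inequality for the short-time Fourier transform with an arbitrary window. We prove that it holds for small sets and fails for large ones, in every dimension. We also prove that the $L^p$ inequality holds for all sets exactly when $p$ is at least a critical exponent, which is finite and greater than $2$. The proofs rely on the diagonalization of radial symbols by Hermite functions and on the Laguerre polynomials.

2020 Mathematics Subject Classification: Primary 81S30; Secondary 35S05, 42B10, 33C45.

## 1. Introduction.

For $h>0$, the Wigner function of two functions $f$ and $g$ in $L^2(\mathbb R^d)$ is
$$H_h(f,g,Z)=\int_{\mathbb R^d}e^{-\frac ih t\cdot\xi}f\Big(x+\frac t2\Big)\overline{g\Big(x-\frac t2\Big)}\,dt,\qquad Z=(x,\xi).\tag{1.1}$$
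It gives the matrix elements of the Weyl operator with symbol $F$:
$$\langle Op_h^{Weyl}(F)f,g\rangle=(2\pi h)^{-d}\int_{\mathbb R^{2d}}F(Z)H_h(f,g,Z)\,dZ.\tag{1.2}$$
Up to a dilation, a constant and a phase, it is also the short-time Fourier transform of $f$ with window $\check g(x)=g(-x)$. Throughout, $f$ and $g$ have norm $1$. When both are the standard Gaussian, $H_h=2^de^{-|Z|^2/h}$.

Let $\Omega\subset\mathbb R^{2d}$ have finite positive measure. Let $\Omega^*$ be the ball centered at $0$ with the same measure, and $R$ its radius. The question is whether
$$\int_\Omega|H_h(f,g,Z)|^p\,dZ\le\int_{\Omega^*}\big(2^de^{-|Z|^2/h}\big)^p\,dZ.\tag{1.3}$$

The known results restrict either the set or the window. On the whole space, Lieb [LI] proved (1.3) for $p\ge2$, and the reverse inequality for $1\le p\le2$. On a ball, the Gaussian maximizes the signed integral of $H_h(f,f,\cdot)$, by Flandrin [FL] and Lieb–Ostrover [L-O]. See [A-J-N] for the corresponding lower bounds on operators with a radial symbol, and [LE] for a survey. Nicola [N] recently deduced from [L-O] that the Gaussian maximizes the $L^2$ norm of the ambiguity function on centered balls. When $g$ is the Gaussian, Nicola and Tilli [N-T] proved (1.3) for all sets (see also [L-S]). For the existence of maximizers on a fixed set, see [N-R-T] and [S-T].

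The case $p=2$ has a further meaning. After rescaling, $|H_h(f,g,\cdot)|^2$ is the Wigner function of a mixed state, called a beam-splitter state. Then (1.3) is the majorization conjecture of [VH-J-C] for these states. Its consequences for Rényi entropies of order at least $1/2$ were obtained in [VH-C]. For general nonnegative Wigner functions the conjecture was disproved in [HE], [L-Q] and [VH-C-C], by states with less entropy than the Gaussian. Lieb's inequality shows that such states cannot be beam-splitter states.

Here both functions and the set are arbitrary, a case which to our knowledge was open. We call $(f,g)$ a Gaussian pair if $f$ and $g$ are exponentials of complex quadratic polynomials with the same quadratic part. Our results are the following.

**Theorem 1.1** *For every $d$ there is $r_d>0$ such that (1.3) holds for all $f$, $g$, all $p\ge1$ and all $\Omega$ with $R^2\le r_dh$. Equality holds only if $(f,g)$ is a Gaussian pair and $\Omega$ is, up to a null set, a superlevel set of $|H_h(f,g,\cdot)|$.*

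**Theorem 1.2** *In every dimension, the following hold with $g=f$.*

*(i) Let $p=1$ and $R^2>(d+1)h/2$, or $p=2$ and $R^2>(d+1)h$. Then (1.3) fails for some $f$ and some $\Omega$ with this value of $R$.*

*(ii) There is $\kappa>1$ such that, whenever $R^2/h$ is large enough, some $f$ and some $\Omega$ with this value of $R$ satisfy*
$$(2\pi h)^{-d}\int_{\mathbb R^{2d}\setminus\Omega}|H_h(f,f,Z)|^2\,dZ\le e^{-2\kappa R^2/h}.\tag{1.4}$$

*(iii) For each $0<p<1$, some $f$ gives $\int_{\mathbb R^{2d}}|H_h(f,f,Z)|^p\,dZ$ a strictly smaller value than the Gaussian does.*

**Theorem 1.3** *For every $d$ there is $p_d$, with $2<p_d<\infty$, such that (1.3) holds for all $f$, $g$ and $\Omega$ if and only if $p\ge p_d$.*

**Remarks**

1 - For $d=1$, set $V_gf(x,\omega)=\int f(y)\overline{g(y-x)}e^{-2i\pi y\omega}dy$. The inequality $\int_\Omega|V_gf|^2\le1-e^{-|\Omega|}$ of [N-T] thus extends to all windows when $|\Omega|$ is small. It does not for any area greater than $4$.

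2 - For the Gaussian and the ball, the left side of (1.4) is at least $e^{-2R^2/h}$, so even the Gaussian rate of decay can be improved. Part (iii) shows that the ranges $p\ge1$ in [LI] and order $\ge1/2$ in [VH-C] are optimal.

3 - Let $F\in L^1$ vanish outside a set as in Theorem 1.1, and let $F^*$ be the radial decreasing rearrangement of $|F|$. Applying the theorem to the sets $\{|F|>\tau\}$ gives the sharp bound
$$\|Op_h^{Weyl}(F)\|\le(\pi h)^{-d}\int F^*(Z)e^{-|Z|^2/h}dZ.$$

4 - The proofs use compactness. They give neither the best $r_d$ nor the value of $p_d$.

We start from the method of [A-J-N]: a radial symbol is diagonal in the Hermite basis, and an inequality on Laguerre polynomials, uniform in the degree, compares all the eigenvalues with the first. We make this comparison two-sided and quantitative. The resulting gap absorbs the deformation of the ball.

Some other ideas are borrowed. Combining sumset estimates, compactness and a second variation follows Christ [C1], [C2]. The reduction modulo a lattice in Lemma 2.5 adapts an argument of Ruzsa [R]. A perturbation of the Gaussian by the third Hermite function already appears in [HE] and [L-Q].

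## 2. Proof of Theorem 1.1.

A dilation reduces all statements to $h=1$. The letters $c$, $C$ denote positive constants depending only on $d$, unless otherwise stated. For $z=(y+i\eta)/\sqrt2\in\mathbb C^d$, set
$$T(z)f(x)=e^{i\eta\cdot(x-y/2)}f(x-y),\qquad V(f,g,z)=\langle T(z)f,g\rangle.$$
We often write $V$ for $V(f,g,\cdot)$. It is continuous, bounded by $1$ and tends to $0$ at infinity. One has
$$T(z)T(z')=e^{i\,{\rm Im}(z\cdot\bar z')}T(z+z'),\qquad H_1(f,g,Z)=2^dV\big(\check f,g,\sqrt2(x+i\xi)\big).\tag{2.1}$$

Let $\mu$ be $\pi^{-d}$ times Lebesgue measure on $\mathbb C^d$, and set
$$\gamma(z)=e^{-|z|^2/2},\qquad B_s=\{|z|^2<s\},\qquad e_k(t)=t^k/k!.$$
Then $\mu(B_s)=e_d(s)$. With $s=2R^2$, inequality (1.3) becomes
$$\int_\Omega|V|^pd\mu\le\int_{B_s}\gamma^pd\mu\qquad\text{if }\mu(\Omega)=e_d(s).\tag{2.2}$$
Lieb's inequality ([LI], or [G], Theorem 3.3.2) reads
$$\int|V|^pd\mu\le(2/p)^d\qquad(p\ge2),\tag{2.3}$$
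with equality for $p=2$.

Let $(u_\alpha)$ be the Hermite basis and $L_n$ the Laguerre polynomials. We use the classical formulas (see [FO])
$$T(z)u_0=\gamma(z)\sum_\alpha\frac{z^\alpha}{\sqrt{\alpha!}}u_\alpha,\qquad V(u_\alpha,u_\alpha,z)=\gamma(z)\prod_{j=1}^dL_{\alpha_j}(|z_j|^2).\tag{2.4}$$

A *symmetry* is a map $(f,g)\mapsto(\omega_1UT(z_1)f,\ \omega_2UT(z_2)g)$, where $U$ is metaplectic and $|\omega_1|=|\omega_2|=1$. It composes $|V|$ with an affine symplectic map. The Gaussian pairs are the images of $(u_0,u_0)$ under symmetries. Let $\delta=\delta(f,g)$ be the distance in $L^2\times L^2$ from $(f,g)$ to the set of Gaussian pairs.

For $p,s>0$, set
$$\Delta_p(s)=\int(|V|^p-e^{-ps/2})_+d\mu-\int(\gamma^p-e^{-ps/2})_+d\mu.$$
Both $\delta$ and $\Delta_p$ are invariant under symmetries. Since the integral of a function over any set is at most the integral of its positive part,
$$\int_\Omega|V|^pd\mu-\int_{B_s}\gamma^pd\mu\le\Delta_p(s)\qquad\text{if }\mu(\Omega)=e_d(s),\tag{2.5}$$
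$$\int_\Omega|V|^pd\mu-\int_{\Omega^*}\gamma^pd\mu\ge\Delta_p(s)\qquad\text{if }\Omega=\{|V|>e^{-s/2}\}.\tag{2.6}$$
For $0<q<p$ and $k=(p-q)/2$, Taylor's formula for $v\mapsto v^{p/q}$ at $e^{-qs/2}$, with integral remainder, gives
$$\frac qp\Delta_p(s)=e^{-ks}\Delta_q(s)+k\int_0^se^{-kt}\Delta_q(t)\,dt.\tag{2.7}$$

We shall deduce Theorem 1.1 from a stability estimate.

**Proposition 2.1** *There are $s_d>0$ and $c>0$ such that, for all $f$, $g$ and $0<s\le s_d$,*
$$\Delta_1(s)\le-c\,s^{d+1}\delta^2.\tag{2.8}$$

The first three lemmas prove (2.8) near the Gaussian pairs. The last two reduce the general case to this one.

**Lemma 2.2** *Let $s\le1/4$. Let $K$ and $k_0$ be the mean values of $T(z)$ and $\gamma(z)$ over $B_s$. If $\varphi$ and $\psi$ are orthogonal to $u_0$, then*
$$|\langle K\varphi,\psi\rangle|\le(k_0-c_1s)\|\varphi\|\|\psi\|,\qquad c_1=\frac1{32(d+1)}.$$

*Proof of Lemma 2.2.* Up to parity, $K$ is a Weyl operator with a radial symbol. As in [A-J-N], it commutes with each partial harmonic oscillator, and is therefore diagonal in the Hermite basis. Its eigenvalues are the mean values over $B_s$ of the second expression in (2.4). We claim that
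$$|L_n(t)|\le1-t/16\qquad(n\ge1,\ 0\le t\le1/4).\tag{2.9}$$

Following Sonin's method (see [S], Chapter VII), set $E=L_n^2+tL_n'^2/n$. The equation $tL_n''+(1-t)L_n'+nL_n=0$ gives $E'=(2t-1)L_n'^2/n$. Since $E(0)=1$, we get $|L_n|\le1$ on $[0,1/2]$.

Now $L_n'=-\sum_{k<n}L_k$. This gives first $L_k(t)\ge1-kt$ on $[0,1/2]$, and then $|L_n'|\ge n/2$ on $[0,1/(2n)]$. For $t\le1/4$ it follows that
$$E(t)\le1-\frac n8\min\Big(t,\frac1{2n}\Big)\le1-\frac t8,$$
which proves (2.9).

If $\alpha_j\ge1$, we thus have $|V(u_\alpha,u_\alpha,z)|\le\gamma(z)-|z_j|^2/32$ on $B_s$. The mean value of $|z_j|^2$ is $s/(d+1)$, and the lemma follows.

**Lemma 2.3** *If $\delta\le1$, a symmetry brings $(f,g)$ to the form*
$$f=au_0+\varphi,\qquad g=bu_0+\psi,\qquad a,b>0,$$
*where the Hermite coefficients satisfy*
$$\varphi_\alpha=\psi_\alpha=0\quad(|\alpha|\le1),\qquad b\varphi_\alpha+a\psi_\alpha=0\quad(|\alpha|=2).\tag{2.10}$$
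*With $\varepsilon^2=\|\varphi\|^2+\|\psi\|^2$, one has $ab\le1-\varepsilon^2/2$ and $\varepsilon^2\le\delta^2\le2\varepsilon^2$.*

*Proof of Lemma 2.3.* Maximize $|\langle f,f_0\rangle\langle g,g_0\rangle|$ over Gaussian pairs. The supremum is at least $1-\delta^2/2$. It is attained, because normalized Gaussians tend weakly to $0$ when their parameters leave every compact set. After a symmetry, the maximizer is $(u_0,u_0)$ and the two scalar products $a,b$ are positive.

Differentiating along translations of $f_0$ or of $g_0$ gives (2.10) for $|\alpha|=1$. Varying the common quadratic part gives ${\rm Re}\langle\varphi/a+\psi/b,v\rangle=0$ for every $v$ in the span of the $u_\alpha$ with $|\alpha|=2$. This completes (2.10).

Finally, $\varepsilon^2=2-a^2-b^2\le2-2ab\le\delta^2$, and $\delta^2\le4-2a-2b\le2\varepsilon^2$.

**Lemma 2.4** *There are $\delta_0,s_0,c>0$ such that (2.8) holds whenever $\delta\le\delta_0$ and $s\le s_0$.*

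*Proof of Lemma 2.4.* We use Lemma 2.3, and may assume $\varepsilon>0$. Write $t=|z|^2$ and $\lambda=e^{-s/2}$. By (2.4),
$$V=\gamma\,(ab+\ell)+V(\varphi,\psi,\cdot),\qquad\ell(z)=\sum_{|\alpha|\ge2}\frac{a\bar\psi_\alpha z^\alpha+b\varphi_\alpha(-\bar z)^\alpha}{\sqrt{\alpha!}}.$$
The function $\ell$ has mean zero on spheres, and its quadratic part is purely imaginary by (2.10). Since $\sum_{|\alpha|=n}|z^\alpha|^2/\alpha!=e_n(t)$, the Cauchy–Schwarz inequality gives
$$\gamma|\ell|\le2\varepsilon\min(t,1),\qquad|{\rm Re}\,\ell|\le C\varepsilon t^{3/2}\quad\text{for }t\le1.\tag{2.11}$$
As $|V(\varphi,\psi,z)|\le\varepsilon^2/2$, it follows that $1-|V|\ge(1-C\varepsilon)(1-\gamma)$ everywhere. For small $\varepsilon$ and $s$, the set $\{|V|>\lambda\}$ therefore lies in $B_{2s}$.

Set $N(z)=\|T(z)\varphi-\psi\|^2$. Then
$${\rm Re}\,V(\varphi,\psi,z)=\frac{\varepsilon^2-N(z)}2,\qquad|{\rm Im}\,V(\varphi,\psi,z)|^2\le\varepsilon^2N(z).$$
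On $B_{2s}$ we have ${\rm Re}\,V\ge1/2$, so $|V|\le{\rm Re}\,V+({\rm Im}\,V)^2$. Hence, on this ball,
$$|V|\le\gamma+\gamma\,{\rm Re}\,\ell+\frac{\varepsilon^2}2(1-\gamma)+C\varepsilon^2s^2-\Big(\frac12-2\varepsilon^2\Big)N.\tag{2.12}$$

Let $\bar N$ be the mean value of $N$ over $B_s$. Lemma 2.2 gives
$$\bar N\ge\varepsilon^2(1-k_0+c_1s).\tag{2.13}$$
We also claim that $N\le C\bar N$ on $B_s$. For $w,z\in B_{s/4}$, (2.1) implies
$$\|T(w)\varphi-\varphi\|\le N(z+w)^{1/2}+N(z)^{1/2}+s\varepsilon.$$
Averaging in $z$ and using (2.13) bounds the left side by $C\bar N^{1/2}$. Since $T(2w)=T(w)^2$, such a bound holds for all $w\in B_s$. Comparison with a point where $N\le\bar N$ proves the claim.

Put $\theta=\min(1,s\varepsilon^2/\bar N)$. Since $1-k_0\le s/2$, we obtain
$$\theta N\le Cs\varepsilon^2\ \text{ on }B_s,\qquad\varepsilon^2(1-k_0+c_1s)\le\theta\bar N\le s\varepsilon^2.$$
In (2.12), replace $N$ by the smaller function $\theta N1_{B_s}$, and call the resulting right side $\gamma+Y$. Then $|Y|\le Y_0:=C(\varepsilon s^{3/2}+\varepsilon^2s)$ on $B_{2s}$, and
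$$\int_{B_s}Yd\mu\le\mu(B_s)\,s\varepsilon^2\Big(-\frac{c_1}2+C(s+\varepsilon^2)\Big).$$

For real $x,y$, one has $(x+y)_+\le x_++y1_{x>0}+|y|1_{|x|\le|y|}$. Apply this with $x=\gamma-\lambda$ and $y=Y$. The part of $B_{2s}$ where $|\gamma-\lambda|\le Y_0$ has measure at most $Cs^{d-1}Y_0$. Thus
$$\Delta_1(s)\le\int_{B_s}Yd\mu+Cs^{d-1}Y_0^2\le s^{d+1}\varepsilon^2\Big(-\frac{c_1}{2\,d!}+C(s+\varepsilon^2)\Big).$$
Since $\varepsilon^2\le\delta^2\le2\varepsilon^2$, the lemma is proved.

For the reduction to this case, set
$$\rho(z)=\min_{|\omega|=1}\|T(z)f-\omega f\|=\big(2-2|V(f,f,z)|\big)^{1/2}.$$
This function is continuous, even and subadditive. Taking $p=2/r^2$ in (2.3) yields
$$\mu\{\rho\le r\}\le4r^{2d}\qquad(0<r\le1).\tag{2.14}$$

**Lemma 2.5** *Given $c_0>0$, there are $r_0$ and $C$, depending on $c_0$ and $d$, with the following property. Suppose that $r\le r_0$ and that $A=\{\rho\le r\}$ satisfies $\mu(A)\ge c_0r^{2d}$. Then, for some real linear symplectic map $S$,*
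$$S^{-1}A\subset\{|z|\le Cr\},\qquad\rho(Sz)\le Cr\quad\text{for }|z|\le r.$$

*Proof of Lemma 2.5.* Let $n=2d$. Choose $z_1,\dots,z_n$ in the compact set $A$ so as to maximize the absolute value of their real determinant. By Cramer's rule,
$$A\subset P:=\Big\{\sum t_jz_j:\ |t_j|\le1\Big\}.$$
Let $\Lambda$ be the lattice generated by the $z_j$. Let $\varpi$ be the projection onto the torus $\mathbb T=\mathbb C^d/\Lambda$, endowed with the measure induced by $\mu$. Then $\mu(\varpi A)\ge2^{-n}\mu(A)$.

By Macbeath's theorem [M], nonempty compact subsets $E,E'$ of a torus satisfy $\mu(E+E')\ge\min(\mu(E)+\mu(E'),\mu(\mathbb T))$. The sum $A_k$ of $k$ copies of $A$ therefore satisfies
$$\mu(\varpi A_k)\ge\min\big(k2^{-n}c_0r^n,\ \mu(\mathbb T)\big).$$

On the other hand, the set $A_k+\{\sum m_jz_j:\ m_j=0,\dots,k-1\}$ has at least $k^n$ points above each point of $\varpi A_k$. On this set $\rho\le(n+1)kr$. If $(n+1)kr\le1$, (2.14) gives
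$$\mu(\varpi A_k)\le4(n+1)^nr^n.$$

Fix $k$ with $k2^{-n}c_0>4(n+1)^n$. For small $r$, the compact set $\varpi A_k$ has full measure, so it equals $\mathbb T$. Every point of $P$ is then the sum of a point of $A_k$ and a point of $\Lambda$ whose coordinates are at most $k+1$ in absolute value. Consequently $\rho\le Cr$ on $P$.

For $z,z'\in P$, choose unimodular multiples $U,U'$ of $T(z),T(z')$ with $\|Uf-f\|=\rho(z)$ and $\|U'f-f\|=\rho(z')$. Since $[U,U']=[U-1,U'-1]$,
$$\big|e^{2i\,{\rm Im}(z\cdot\bar z')}-1\big|\,|\langle U'Uf,f\rangle|\le2\rho(z)\rho(z')\le Cr^2.$$
The scalar product has modulus at least $1/2$ for small $r$. As $P\times P$ is connected and contains the origin, we get $|{\rm Im}(z\cdot\bar z')|\le Cr^2$.

Let $M:\mathbb R^n\to\mathbb C^d$ send the canonical basis to the vectors $z_j/r$. The pullback of the symplectic form by $M$ has bounded coefficients. Its determinant is bounded below, since $\mu(P)\ge c_0r^n$. By the orthogonal normal form of skew-symmetric matrices, it is also the pullback by a map $M'$ with $\|M'\|+\|M'^{-1}\|\le C$.

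Then $S=MM'^{-1}$ is symplectic, and $S^{-1}P$ lies between the balls of radii $r/C$ and $Cr$. The subadditivity of $\rho$ finishes the proof.

**Lemma 2.6** *Let $s_k\to0$, and suppose that the pairs $(f_k,g_k)$ satisfy $\liminf s_k^{-d-1}\Delta_1(s_k)\ge0$. Then $\delta(f_k,g_k)\to0$ along a subsequence.*

*Proof of Lemma 2.6.* Set $r_k=\sqrt{s_k}$ and
$$Q_k(\zeta)=r_k^{-2}\min_{|\omega|=1}\|T(r_k\zeta)f_k-\omega g_k\|^2=\frac{2-2|V(f_k,g_k,r_k\zeta)|}{s_k}.$$
Since $e^{-s/2}\ge1-s/2$, the hypothesis implies
$$\liminf\int(1-Q_k)_+d\mu\ge I:=\int(1-|\zeta|^2)_+d\mu.\tag{2.15}$$
For large $k$ we thus have $\mu\{Q_k<1\}\ge I/2$. After a symmetry, $\|f_k-g_k\|<r_k$. The function $\rho$ associated with $f_k$ then satisfies $\rho(r_k\zeta)\le2r_k$ wherever $Q_k(\zeta)<1$.

Apply Lemma 2.5 with $r=2r_k$, and let the corresponding metaplectic operator act on both functions. We may now assume that the sets $\{Q_k<1\}$ lie in a fixed ball, and that $\rho(z)\le Cr_k$ for $|z|\le r_k$. For purely imaginary $z$, the latter bound gives
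$$\iint\big(1-\cos\eta\cdot(x-x')\big)|f_k(x)|^2|f_k(x')|^2dx\,dx'\le Cr_k^2\qquad(|\eta|\le r_k).$$
The mean of $1-\cos\eta\cdot v$ over $|\eta|\le r_k$ is at least $c\min(r_k^2|v|^2,1)$. Hence some point $x_k$ satisfies
$$\int\min(|x-x_k|^2,r_k^{-2})|f_k(x)|^2dx\le C.$$
Real $z$ gives the same estimate for the Fourier transform. After a common phase space translation of $f_k$ and $g_k$, which does not change $Q_k$,
$$\int\min(|x|^2,r_k^{-2})\big(|f_k(x)|^2+|\hat f_k(x)|^2\big)dx\le C.\tag{2.16}$$

By the Kolmogorov–Riesz criterion, we may assume that $f_k\to f$ in $L^2$. Then $g_k\to f$, and $x_jf,\partial_jf\in L^2$. We may also assume that $(g_k-f_k)/r_k$ has a weak limit $w$.

For $\zeta=(y+i\eta)/\sqrt2$, put $X(\zeta)=i\eta\cdot x-y\cdot\nabla$. By (2.16), the sequence $(T(r_k\zeta)f_k-g_k)/r_k$ is bounded in $L^2$. Testing against Schwartz functions shows that it tends weakly to $X(\zeta)f-w$. Its projection onto $g_k^\perp$ has squared norm at most $Q_k(\zeta)$. If $\Pi$ is the projection onto $f^\perp$, it follows that
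$$\liminf Q_k(\zeta)\ge\|\Pi(X(\zeta)f-w)\|^2\ge Q(\zeta-\zeta_0),\qquad Q(\zeta)=\|\Pi X(\zeta)f\|^2.$$
Here $\zeta_0$ minimizes the middle expression. The form $Q$ is positive definite, since $X(\zeta)$ has no eigenvector for $\zeta\ne0$. Fatou's lemma on the fixed ball and (2.15) give $\int(1-Q)_+d\mu\ge I$.

By Williamson's normal form, a metaplectic operator applied to $f$ makes $Q=\sum\nu_j|\zeta_j|^2$. The last inequality becomes $\prod\nu_j\le1$. After a translation, $x_jf$ and $\partial_jf$ are orthogonal to $f$, and then
$$\|(x_j+\partial_j)f\|^2=\nu_j-1.$$
So every $\nu_j$ equals $1$, and the transformed $f$ is a multiple of $u_0$. Thus $(f,f)$ is a Gaussian pair, which proves the lemma.

*End of the proof of Theorem 1.1.* If Proposition 2.1 were false, there would be $s_k\to0$ and pairs $(f_k,g_k)$ with $\Delta_1(s_k)>-s_k^{d+1}\delta(f_k,g_k)^2/k$. Since $\delta$ is bounded, Lemma 2.6 applies, and its conclusion contradicts Lemma 2.4.

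Now (2.5), (2.7) with $q=1$, and (2.8) give (2.2) for $p\ge1$ and $s\le s_d$. Equality forces $\delta=0$, so the pair is Gaussian by Lemma 2.3. It also forces equality in (2.5), so $\Omega=\{|V|>e^{-s/2}\}$ up to a null set. The theorem holds with $r_d=s_d/2$.

## 3. Proof of Theorem 1.2.

Let $\alpha=(n,0,\dots,0)$ with $n\ge1$, and take
$$g=\frac{u_0+\varepsilon u_\alpha}{\sqrt{1+\varepsilon^2}},\qquad V=V(\check g,g,\cdot).$$
By (2.1), this function represents $H_1(g,g,\cdot)$. By (2.4),
$$V=\gamma\,\frac{1+\varepsilon\ell+\varepsilon^2q}{1+\varepsilon^2},\qquad\ell=\frac{2\,{\rm Re}\,z_1^n}{\sqrt{n!}},\qquad q=\sum_{k=0}^n(-1)^{n-k}\binom nke_k(|z_1|^2).$$

**Lemma 3.1** *For $p>0$, one has $\Delta_p(s)=\varepsilon^2J_p(s)+o(\varepsilon^2)$, locally uniformly in $s>0$, where*
$$J_p(s)=p\int_0^se^{-pt/2}P_n(t)\,dt,\qquad P_n=\sum_{k=0}^{n-1}(-1)^{n-k}\binom nke_{k+d-1}-e_{d-1}+2e_{n+d-2}.$$

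*Proof of Lemma 3.1.* As $\varepsilon\to0$, $V$ tends uniformly to $\gamma$. On bounded sets it is positive and smooth in $(\varepsilon,z)$, and $V^p=\gamma^p+\varepsilon F_1+\varepsilon^2F_2+O(\varepsilon^3)$, with
$$F_1=p\gamma^p\ell,\qquad F_2=p\gamma^p\Big(q-1+\frac{p-1}2\ell^2\Big).$$
Write $F^\sharp(t)$ for the density of the image of $Fd\mu$ under $t=|z|^2$. Polar coordinates give
$$\big(e_k(|z_1|^2)\big)^\sharp=e_{k+d-1},\qquad\ell^\sharp=0,\qquad(\ell^2)^\sharp=2e_{n+d-1}.$$

The sphere $|z|^2=s$ is a regular level set of $\gamma$, so we may differentiate $\Delta_p(s)$ twice in $\varepsilon$ by the coarea formula. The first derivative vanishes at $0$, and the coefficient of $\varepsilon^2$ is
$$\int_0^sF_2^\sharp(t)\,dt+\frac{(F_1^2)^\sharp(s)}{pe^{-ps/2}}.$$
The second term equals
$$2pe^{-ps/2}e_{n+d-1}(s)=p\int_0^se^{-pt/2}\big(2e_{n+d-2}-pe_{n+d-1}\big)(t)\,dt.$$
Adding the two integrals proves the lemma.

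*Proof of (i).* Take $n=3$. Then $P_3=-e_{d+1}+3e_d-2e_{d-1}$, and
$$J_1(s)=2e^{-s/2}e_d(s)\Big(\frac s{d+1}-1\Big),\qquad J_2(s)=2e^{-s}e_d(s)\Big(\frac s{d+1}-2\Big).$$
Under either hypothesis, $J_p(s)>0$ for $s=2R^2$.

Choose $s_\varepsilon$ so that $\Omega=\{|V|>e^{-s_\varepsilon/2}\}$ has measure $e_d(s)$. This is possible because the level sets of $V$ are null, and $s_\varepsilon\to s$. For small $\varepsilon$ we have $\Delta_p(s_\varepsilon)>0$, so (2.2) fails by (2.6).

For $n=4$ the function $g$ is even, so $V$ is its ambiguity function, and $P_4=2(-e_{d+2}+3e_{d+1}-2e_d)$. The same proof applies with $d+2$ in place of $d+1$. In particular, the theorem of [N] does not extend from balls to all sets.

*Proof of (iii).* Take $n=3$ again. For $|z|\le\varepsilon^{-1/4}$, the expansion of $V^p$ above holds with a remainder bounded by $\varepsilon^3\gamma^p$ times a fixed polynomial. The region $|z|>\varepsilon^{-1/4}$ contributes $O(\varepsilon^k)$ to the integrals, for every $k$. With $y=2/p$, we get
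$$\int|V|^pd\mu=y^d-\varepsilon^2p\,y^d(y-1)(y-2)+O(\varepsilon^3).$$
For $p<1$ and small $\varepsilon>0$, this is less than $y^d=\int\gamma^pd\mu$.

*Proof of (ii).* We use the classical cubic phase function $f(x)=u_0(x)e^{i\beta x_1^3/3}$. Let $Z'$ denote all the coordinates of $Z$ except $\xi_1$. From (1.1),
$$W(Z):=2^{-d}H_1(f,f,Z)=e^{-|Z'|^2}A(\xi_1-\beta x_1^2),$$
where
$$A(\eta)=\pi^{-1/2}\int_{\mathbb R}e^{-y^2-2iy\eta+2i\beta y^3/3}dy.$$
Moving the contour to $\mathbb R-iv$, with $|\beta v|\le1/4$, gives
$$|A(\eta)|\le\sqrt2\exp\Big(v^2-\frac23\beta v^3-2v\eta\Big).\tag{3.1}$$

Take $\beta=b/\sqrt L$, where $b>0$ is small and $L$ is large. For $|w|\le\sqrt L$, define $v$ and $\eta(w)$ by
$$w=v(1-4\beta v/3)^{1/2},\qquad\eta(w)=v-\beta v^2,$$
on the branch through $0$. Then (3.1) reads $|A(\eta(w))|\le\sqrt2e^{-w^2}$. Inverting the series, we find
$$v=w+\frac23\beta w^2+\frac{10}9\beta^2w^3+O(\beta^3w^4),\qquad\eta'(w)=1-\frac23\beta w-\frac23\beta^2w^2+O(|\beta w|^3).$$

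Set
$$\Omega=\{Z:\ \xi_1=\beta x_1^2+\eta(w),\ \ w^2+|Z'|^2<L\}.$$
Its volume is the integral of $\eta'(w)$ over the ball of radius $\sqrt L$. The ratio of the two volumes is independent of $L$, and equals $1-cb^2+O(b^3)$. Fix $b$ so that this ratio is $\vartheta^d$ with $\vartheta<1$. Then $R^2=\vartheta L$.

Outside $\Omega$ we have $|W|\le\sqrt2e^{-L}$. This is immediate when $\xi_1-\beta x_1^2$ lies between $\eta(-\sqrt L)$ and $\eta(\sqrt L)$. Otherwise, use (3.1) with the value of $v$ at the nearer endpoint.

Finally, the choices $v=\pm1$ give $|A(\eta)|\le Ce^{-2|\eta|}$. For each $0<\tau<2$, the integral of $|W|^\tau$ is therefore bounded independently of $L$, and
$$\int_{\mathbb R^{2d}\setminus\Omega}|W|^2dZ\le C_\tau e^{-(2-\tau)L}.$$
Choosing $\kappa>1$ and $\tau$ with $2\kappa\vartheta<2-\tau$ gives (1.4) for large $L$.

## 4. Proof of Theorem 1.3.

We first bound the failure of (2.2) for $p=2$.

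**Lemma 4.1** *For all $f$, $g$ and $s>0$, one has $\Delta_2(s)\le5\delta^2$.*

*Proof of Lemma 4.1.* Since $\Delta_2\le1$, we may assume $\delta\le1$ and use Lemma 2.3. Write
$$V=\tfrac12V(abu_0+2b\varphi,u_0,\cdot)+\tfrac12V(u_0,abu_0+2a\psi,\cdot)+V(\varphi,\psi,\cdot).$$
The theorem of [N-T] states, in every dimension, that for all $v\in L^2$,
$$\|V(v,u_0,\cdot)\|_{L^2(\Omega,\mu)}\le\|v\|\,\|\gamma\|_{L^2(\Omega^*,\mu)}.$$
It applies to the first two terms, with $\|v\|\le1+2\varepsilon^2$, because $|V(u_0,v,z)|=|V(v,u_0,-z)|$. The third term has $L^2(\mu)$ norm at most $\varepsilon^2/2$. Hence
$$\|V\|_{L^2(\Omega,\mu)}\le\|\gamma\|_{L^2(\Omega^*,\mu)}+\tfrac52\varepsilon^2.$$
Both norms are at most $1$, so the lemma follows from (2.6).

*End of the proof of Theorem 1.3.* By (2.7) and (2.8), $\Delta_2(t)\le-ct^{d+1}\delta^2$ for $t\le s_d$. Let $p>2$, $k=(p-2)/2$ and $s>s_d$. Formula (2.7) with $q=2$ and Lemma 4.1 give
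$$\frac2p\Delta_p(s)\le\delta^2\Big(5e^{-ks_d}-ck\int_0^{s_d}e^{-kt}t^{d+1}dt\Big).$$
As $k\to\infty$, the subtracted term is equivalent to $c\,(d+1)!\,k^{-d-1}$. The bracket is therefore negative for large $p$. Together with (2.5) and Theorem 1.1, this proves (2.2) for all sets when $p$ is large.

Let $\mathcal P$ be the set of exponents $p>0$ for which (2.2) holds for all $f$, $g$ and $\Omega$. It is nonempty, and it is closed in $(0,\infty)$ by dominated convergence. By (2.5) and (2.6), $p\in\mathcal P$ exactly when $\Delta_p(s)\le0$ for all $f$, $g$ and $s$. By (2.7), this property passes to every larger exponent. Finally, $2\notin\mathcal P$ by Theorem 1.2. Hence $\mathcal P=[p_d,\infty)$ with $2<p_d<\infty$.

## References.

[A-J-N] L. Amour, L. Jager, J. Nourrigat, *Lower bounds for pseudodifferential operators with a radial symbol*, arXiv, March 2014.

[C1] M. Christ, *A sharpened Hausdorff–Young inequality*, arXiv:1406.1210.

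[C2] M. Christ, *On an extremization problem concerning Fourier coefficients*, arXiv:1506.00153.

[FL] P. Flandrin, *Maximum signal energy concentration in a time-frequency domain*, Proc. IEEE ICASSP (1988), 2176–2179.

[FO] G. B. Folland, *Harmonic analysis in phase space*, Princeton University Press, 1989.

[G] K. Gröchenig, *Foundations of time-frequency analysis*, Birkhäuser, 2001.

[HE] Z. He, *Wigner entropy below vacuum: physical counterexamples and stability limits*, arXiv:2609.13312.

[LE] N. Lerner, *Integrating the Wigner distribution on subsets of the phase space, a survey*, arXiv:2102.08090.

[LI] E. H. Lieb, *Integral bounds for radar ambiguity functions and Wigner distributions*, J. Math. Phys. **31** (1990), 594–599.

[L-O] E. H. Lieb, Y. Ostrover, *Localization of multidimensional Wigner distributions*, J. Math. Phys. **51** (2010), 102101.

[L-S] E. H. Lieb, J. P. Solovej, *Proof of an entropy conjecture for Bloch coherent spin states and its generalizations*, Acta Math. **212** (2014), 379–398.

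[L-Q] A.-X. Liu, C.-F. Qiao, *Radial coarse graining restores vacuum majorization in Wigner phase space*, arXiv:2609.23277.

[M] A. M. Macbeath, *On measure of sum sets. II. The sum-theorem for the torus*, Proc. Cambridge Philos. Soc. **49** (1953), 40–43.

[N] F. Nicola, *On the concentration of the ambiguity function on centered balls*, arXiv:2611.31326.

[N-R-T] F. Nicola, J. L. Romero, S. I. Trapasso, *On the existence of optimizers for time-frequency concentration problems*, Calc. Var. Partial Differential Equations **62** (2023).

[N-T] F. Nicola, P. Tilli, *The Faber–Krahn inequality for the short-time Fourier transform*, Invent. Math. **230** (2022), 1–30.

[R] I. Z. Ruzsa, *Diameter of sets and measure of sumsets*, Monatsh. Math. **112** (1991), 323–328.

[S-T] E. A. T. Svela, S. I. Trapasso, *A quantum harmonic analysis approach to nonlinear time-frequency concentration*, arXiv:2605.28786.

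[S] G. Szegő, *Orthogonal polynomials*, fourth edition, American Mathematical Society, 1975.

[VH-C] Z. Van Herstraeten, N. J. Cerf, *Wigner entropy conjecture and the interference formula in quantum phase space*, arXiv:2411.05562.

[VH-C-C] Z. Van Herstraeten, N. J. Cerf, U. Chabaud, *Wigner-positive quantum states can have lower entropy than the vacuum*, arXiv:2609.24670.

[VH-J-C] Z. Van Herstraeten, M. G. Jabbour, N. J. Cerf, *Continuous majorization in quantum phase space*, Quantum **7** (2023), 1021.
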